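# The asymptotic number of conjugacy classes of the unitriangular group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, uniform in $q$ and with exponentially small relative error, for the number of conjugacy classes of the group of $n\times n$ unitriangular matrices over $\mathbb F_q$. In particular this number is $q^{n^2/12+O(n)}$, so Higman's 1960 lower bound is sharp. We also determine the leading term as $q\to\infty$ for every $n$, proving a conjecture of Lim. The proofs rest on an exact formula for the class number in terms of vector bundles on the weighted projective line of type $(2,3,6)$.

## 1. Introduction

Let $U_n(q)$ be the group of upper unitriangular $n\times n$ matrices over $\mathbb F=\mathbb F_q$. Let $k(U_n(q))$ be its number of conjugacy classes, which is also its number of irreducible characters. Higman [Hi] asked how fast this number grows and whether it is a polynomial in $q$. Classifying the characters is a wild problem. This is the motivation for supercharacter theories such as that of Andrews [An], which replace them by coarser objects that can be counted. Here we count the irreducible characters themselves and answer Higman's first question.

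**Previous results.** Higman proved
$$q^{(1/12+o(1))n^2}\le k(U_n(q))\le q^{(1/4+o(1))n^2}.$$
Vera-López and Arregi [VA] lowered $1/4$ to $1/6$. The best upper bound we know of is Soffer's [So], with constant $7/44$. Put
$$\nu(n)=\Big\lfloor \frac{n(n+6)}{12}\Big\rfloor,\qquad K_n=\frac n{\gcd(n,6)}\ \ (n\ne7),\qquad K_7=8 .$$
Using supercharacters, Lim [L1, L2] proved
$$k(U_n(q))\ge K_n(q-1)^{\nu(n)},\tag{1}$$
improving for large $q$ a lower bound of Vera-López and Arregi with the same exponent. Lim conjectured that $k(U_n(q))\sim K_nq^{\nu(n)}$ as $q\to\infty$. For $n\le16$ this follows from the computations of Pak and Soffer [PS].

**Results.** Let $G_j(n)$ be the number of chains of subspaces $0=W_0\subseteq W_1\subseteq\dots\subseteq W_j=\mathbb F^n$, and set
$$Z(n)=\frac{G_2(n)\,G_3(n)}{(q-1)(q^2-1)\cdots(q^{n-1}-1)} .$$

**Theorem 1.** *There are absolute constants $C,c,n_0>0$ such that the following hold for every prime power $q$.*

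(a) *For all $n\ge1$, we have $q^{\nu(n)}\le k(U_n(q))\le Cn\,q^{\nu(n)}$.*

(b) *For all $n\ge n_0$,*
$$\Big|\,k(U_n(q))-\frac n6\,Z(n)\Big|\le q^{\nu(n)-cn}.$$

(c) *For all $n\geq 1$, we have $k(U_n(q))=K_nq^{\nu(n)}+O_n(q^{\nu(n)-1})$.*

To make (b) explicit, put
$$\varphi=\prod_{i\ge1}(1-q^{-i}),\qquad \Theta_j(n)=\sum_{\substack{u\in\mathbb Z^j\\ u_1+\dots+u_j=n}}q^{-\frac12\sum_i(u_i-n/j)^2}.$$
The theta series $\Theta_j(n)$ depends only on $q$ and on $n \bmod j$.

**Corollary 2.** *For an absolute constant $c>0$, uniformly in $q$ as $n\to\infty$,*
$$k(U_n(q))=\frac n6\cdot\frac{\Theta_2(n)\,\Theta_3(n)}{\varphi^4}\cdot q^{n(n+6)/12}\,\big(1+O(q^{-cn})\big).$$

*Proof.* The number $G_j(n)$ is the sum of the $q$-multinomial coefficients
$$\binom nu_q=q^{(n^2-\sum u_i^2)/2}\,\frac{\varphi_n}{\varphi_{u_1}\cdots\varphi_{u_j}},\qquad \varphi_r=\prod_{i\le r}(1-q^{-i})\in(\tfrac14,1].\tag{2}$$
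We have $\varphi_r=\varphi\,(1+O(q^{-r}))$, and the terms with some $u_i<n/4$ are negligible. Now apply (b). ∎

Formula (2) and the identity $\nu(n)=\lfloor n^2/4\rfloor+\lfloor n^2/3\rfloor-\binom n2$ also give
$$Z(n)\le Cq^{\nu(n)},\qquad \frac n6Z(n)=\frac{n}{\gcd(n,6)}\,q^{\nu(n)}+O_n(q^{\nu(n)-1}).\tag{3}$$

By (c) and the Lang–Weil estimate, the variety of commuting pairs of strictly upper triangular matrices over $\overline{\mathbb F}_p$ has dimension $\binom n2+\nu(n)$, with exactly $K_n$ components of that dimension.

We do not settle Higman's second question. Part (b) does show that, for large $n$, any failure of polynomiality lies at least $cn$ orders below the leading term.

**Method.** The number $k(U_n(q))$ counts lattices over the cusp $\mathbb F[[t^2,t^3]]$ equipped with a decorated complete flag. We keep only six steps of the flag. The resulting objects are classified by vector bundles on a weighted projective line of tubular type, and these are well understood. Restoring the flag costs about $6\binom{n/6}2\approx n^2/12$ parameters.

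The passage from lattices to bundles is in the spirit of Kahn [Ka], and it uses a modification argument like Langton's [La]. Six blocks are also the tame case for parabolic group actions [BH].

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line. We write $\hom=\dim_{\mathbb F}\operatorname{Hom}$. The *mass* of a collection of objects is $\sum 1/|\operatorname{Aut}|$, summed over isomorphism classes.

## 2. Bundles on the weighted projective line of type (2,3,6)

This section collects the known results that we use. A *bundle* means a vector bundle on the weighted projective line of type $(2,3,6)$ over $\mathbb F$.

### 2.1. Two descriptions

The category of bundles has two standard descriptions [GL, Le].

**Parabolic description.** A bundle $E$ is a vector bundle $E_0$ on $\mathbb P^1$ with increasing flags of $p=2,3,6$ steps in the fibres at three rational points. Steps may be trivial, and morphisms preserve the flags. The *type* of $E$ is the list $(u_{p,i})$ of dimensions of the successive quotients. The degree and slope are
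$$\deg E=6\deg E_0-\sum_{p,i}\frac 6p(i-1)u_{p,i},\qquad \mu_E=\frac{\deg E}{r_E},$$
where $r_E$ is the rank. We put $v(E)=(u_{p,i}-r_E/p)_{p,i}\in\frac16\mathbb Z^{11}$.

**Graded description.** Let $R=\mathbb F[x,y]$ with $\deg x=2$ and $\deg y=3$. This is the coordinate ring of the weighted projective line of type $(2,3)$, and we place the weight $6$ at the point $y^2=x^3$. A bundle is then a graded free $R$-module $P$ of finite rank with a flag
$$0=W_0\subseteq W_1\subseteq\dots\subseteq W_6=V,\qquad V=P/(x-1,y-1)P .$$
Morphisms are the $R$-linear maps of degree zero that preserve the flags.

The *twist* $E(j)$ is $P(j)$ with the same flag. It has slope $\mu_E+j$. Put
$$\bar E_b=W_b/W_{b-1},\qquad \bar E=\bigoplus_{b=1}^6\bar E_b .$$
We call the $\bar E_b$ the *blocks*. The functor $E\mapsto\bar E$ is exact on short exact sequences of bundles. Viewed as a torsion sheaf, $\bar E=E/E^-$, where $E^-$ is the tensor product of $E$ with a fixed line bundle of degree $-1$. Thus a map $E\to E'$ induces zero on $\bar E$ exactly when it lands in $E'^-$.

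### 2.2. Classification

The parabolic Riemann–Roch formula for $\chi=\hom-\dim\operatorname{Ext}^1$ is
$$\chi(E,E')=rr'+r\deg E_0'-r'\deg E_0-\sum_p\sum_{i<j}u_{p,i}u'_{p,j}.$$
Since $\sum_p\frac{p-1}{2p}=1$, it can be rewritten as
$$\chi(E,E')=\frac{rr'}6(\mu_{E'}-\mu_E)+B(v(E),v(E')).\tag{4}$$
Here $B(v,v')=-\sum_p\sum_{i<j}v_{p,i}v'_{p,j}$, so $B(v,v)=|v|^2/2$.

The following facts are due to Geigle–Lenzing [GL] and Lenzing–Meltzer [LM]. For finite ground fields see [Sc, Lecture 4] and [BS].

* There is a duality $\operatorname{Ext}^1(X,Y)\cong\operatorname{Hom}(Y,\tau X)^*$, where $\tau$ is tensoring with a line bundle of degree $0$ and order $6$.
* Every indecomposable bundle is semistable.
* The semistable bundles of each rational slope form an exact abelian subcategory equivalent to the category of torsion sheaves.

Each of these subcategories is therefore a direct sum of uniserial categories, called *tubes*. Three tubes are *exceptional*. They are the categories of nilpotent representations of cyclic quivers with $2$, $3$ and $6$ vertices, and $\tau$ permutes their simple objects cyclically. The other tubes are *homogeneous*. They are indexed by the remaining closed points of $\mathbb P^1$, and a point of degree $e$ gives the finite length modules over $\mathbb F_{q^e}[[z]]$.

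We call an indecomposable bundle *homogeneous* or *special* according as its tube is homogeneous or exceptional. For indecomposable $X$ and $Y$, the facts above give:

* **(T1)** If $\mu_X<\mu_Y$, then $\operatorname{Hom}(Y,X)=0$ and $\hom(X,Y)=\chi(X,Y)$.
* **(T2)** If $\mu_X=\mu_Y$, then $\hom(X,Y)\le\min(r_X,r_Y)$, and $\operatorname{Hom}(X,Y)=0$ unless $X$ and $Y$ lie in the same tube.
* **(T3)** We have $|v(X)|^2\le2$, and $v(X)=0$ if $X$ is homogeneous.

The *summands* of a bundle are its indecomposable summands, counted with multiplicity. Its *slopes* are the slopes of its summands.

### 2.3. Counting formulas

By Siegel's formula [HN], the vector bundles on $\mathbb P^1$ of rank $r$ and any fixed degree have mass
$$S(r)=\frac1{(q^r-1)\prod_{i<r}(q^i-1)^2}.\tag{5}$$
Multiplying by the numbers (2) of flags at the three points gives
$$\operatorname{mass}\{E:\ r_E=r,\ \deg E=d,\ v(E)=v\}\le Cq^{-|v|^2/2}.\tag{6}$$

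We also use a theorem of Mellit [Me, §5]. Fix a partition $\lambda$ of $n$ and weak compositions $u^1,u^2,u^3$ of $n$. Consider pairs $(\mathcal E,\theta)$ such that:

* $\mathcal E$ is a rank $n$ vector bundle $\mathcal E_0$ on $\mathbb P^1$ with no subbundle of positive degree, together with flags of types $u^1,u^2,u^3$ at three rational points;
* $\theta$ is a nilpotent endomorphism preserving the flags, with $\operatorname{rank}\theta^{i-1}-\operatorname{rank}\theta^i=\lambda_i$ for all $i$.

Then
$$\sum_{(\mathcal E,\theta)}\frac{z^{-\deg \mathcal E_0}}{|\operatorname{Aut}(\mathcal E,\theta)|}=\frac{\prod_{j=1}^3[\mathbf x^{u^j}]\,\tilde H_\lambda(\mathbf x;q,z)}{\prod_{\square\in\lambda}(q^{a}-z^{l+1})(q^{a+1}-z^{l})}.\tag{7}$$
Here $a$ and $l$ are the arm and leg of a cell, and $\tilde H_\lambda$ is the modified Macdonald polynomial. Its monomial coefficients lie in $\mathbb N[q,z]$ by [HHL]. By [Ma, VI.8],
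$$\tilde H_\lambda(\mathbf x;q,1)=\prod_i\ \sum_u\binom{\lambda_i}u_q\mathbf x^u.\tag{8}$$

## 3. An exact formula for the class number

Let $\mathbb K=\mathbb F((t))$ and $\mathcal O=\mathbb F[[t^2,t^3]]=\mathbb F+t^2\mathbb F[[t]]$. For a finite algebra $S$, let $\operatorname{com}(S)$ be the number of commuting pairs in $S$.

### 3.1. A double coset count

Let $\mathfrak g=\prod_bM_{m_b}(\mathbb F)$ with $\sum m_b=n$, and let $G=\prod_bGL_{m_b}$. A *complete flag* $F$ means a complete flag in each $\mathbb F^{m_b}$. Let $\mathfrak b_F\subseteq\mathfrak g$ be its stabilizer, and let $\mathfrak n_F$ be the radical of $\mathfrak b_F$. Let $\tilde U\subset G(\mathbb K)$ consist of the upper triangular matrices with diagonal entries in $t^{\mathbb Z}(1+t\mathbb F[[t]])$.

For a unital subalgebra $A\subseteq\mathfrak g$, let $A^\perp$ be its orthogonal complement for the trace form. This is an $A$-bimodule, so
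$$H_A=A^\times+tA^\perp+t^2\mathfrak g[[t]]$$
is a group. Define
$$w(A)=\frac{(q-1)^n}{|A^\times|}\sum_F\operatorname{com}(A\cap\mathfrak n_F).$$

**Lemma 3.** *The number of double cosets $H_A\backslash G(\mathbb K)/\tilde U$ is $w(A)$.*

*Proof.* The Iwasawa decomposition gives $G(\mathbb K)=G(\mathbb F[[t]])\tilde U$. Let $U\subset G(\mathbb F)$ be the unitriangular subgroup. Take the quotient of $G(\mathbb K)/\tilde U$ by the normal subgroup $1+tA^\perp+t^2\mathfrak g[[t]]$ of $H_A$. Using representatives $(1+t\eta)g$, we identify this quotient with the set of pairs
$$gU\in G(\mathbb F)/U,\qquad \eta\in\mathfrak g/(\mathfrak b_F+A^\perp),$$
where $F$ is the flag of $g$. The space containing $\eta$ is dual to $S=A\cap\mathfrak n_F$.

The stabilizer of $gU$ in $A^\times$ is $1+S$. A finite group has equally many orbits on a finite vector space and on its dual, so $1+S$ has $\operatorname{com}(S)/|S|$ orbits on $S^*$. The number of $A^\times$-orbits on pairs is therefore
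$$\sum_{gU}\frac{|S|}{|A^\times|}\cdot\frac{\operatorname{com}(S)}{|S|}.$$
There are $(q-1)^n$ cosets $gU$ over each flag. ∎

For $A=\mathfrak g=M_n(\mathbb F)$ we have $H_A=GL_n(\mathcal O)$ and $w(A)=\operatorname{com}(\mathfrak n_F)/|\mathfrak n_F|$. Hence
$$k(U_n(q))=|GL_n(\mathcal O)\backslash GL_n(\mathbb K)/\tilde U|.\tag{9}$$

### 3.2. Flagged lattices

A *flagged lattice* $M=(L,\mathcal W)$ is a free $\mathcal O$-module $L$ of finite rank with a six-step flag $\mathcal W$ of $\mathbb K$-subspaces in $L\otimes\mathbb K$.

Let $E=(P,W)$ be a bundle, and let $P$ have a homogeneous basis $e_i$ with degrees $a_i$. Put $L=P\otimes_R\mathcal O$, where $x\mapsto t^2$ and $y\mapsto t^3$. Identify the fibre $V$ with the $\mathbb F$-span of the vectors $\bar e_i=t^{-a_i}e_i$. This span does not depend on the homogeneous basis, and $L\otimes\mathbb K=V((t))$. Define the flagged lattice
$$\hat E=(L,\,W\otimes\mathbb K).$$
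This construction respects direct sums, and $\widehat{E(1)}\cong\hat E$.

Let $\mathfrak A_j\subseteq\operatorname{End}V$ be the space of maps induced by degree zero homomorphisms $P\to P(j)$. It is spanned by the matrix units $\bar e_i\mapsto\bar e_l$ for which $j+a_i-a_l$ lies in $\Gamma=\{0,2,3,4,\dots\}$. Thus $\operatorname{End}_{\mathcal O}L$ consists of the Laurent series $\sum t^j\alpha_j$ with $\alpha_j\in\mathfrak A_j$. An integer $\gamma$ lies in $\Gamma$ exactly when $1-\gamma$ does not. Therefore
$$\mathfrak A_j^\perp=\mathfrak A_{1-j}.\tag{10}$$

Let $\mathfrak p\subseteq\operatorname{End}V$ be the stabilizer of $W$, and let $\mathfrak u=\mathfrak p^\perp$. Then $\mathfrak g=\mathfrak p/\mathfrak u=\prod_b\operatorname{End}\bar E_b$. Call $E$ *narrow* if any two of its slopes differ by less than $1$.

**Lemma 4.** *Let $E$ be narrow, and let $A=\operatorname{End}E$.*

(i) *The algebra $A$ embeds in $\mathfrak g$.*

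(ii) *We have $\mathfrak A_j+\mathfrak p=\operatorname{End}V$ for all $j\ge1$.*

(iii) *The image of $\operatorname{Aut}\hat E$ in $G(\mathbb K)$ is $H_A$.*

*Proof.* By (T1), $\operatorname{Hom}(E,E^-)=0$, and $\operatorname{Hom}(E,E(j))=0$ for $j<0$. This gives (i). It also gives $\mathfrak A_0\cap\mathfrak u=0$, and $\mathfrak A_j\cap\mathfrak p=0$ for $j<0$. Taking orthogonal complements and using (10) proves (ii).

Let $A_j$ be the image of $\mathfrak A_j\cap\mathfrak p$ in $\mathfrak g$. By (10),
$$\big((\mathfrak A_j\cap\mathfrak p)+\mathfrak u\big)^\perp=(\mathfrak A_{1-j}\cap\mathfrak p)+\mathfrak u,$$
so $A_j^\perp=A_{1-j}$ in $\mathfrak g$. Hence $A_0=A$, $A_1=A^\perp$, and $A_j=\mathfrak g$ for $j\ge2$. Finally, $\operatorname{End}\hat E=\prod_{j\ge0}t^j(\mathfrak A_j\cap\mathfrak p)$, and its units are the series with invertible constant term. This proves (iii). ∎

**Lemma 5.** *Every flagged lattice is isomorphic to $\hat E$ for a bundle $E$ with all slopes in $[0,1)$. This bundle is unique up to isomorphism.*

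*Proof.* A *frame* of $M=(L,\mathcal W)$ is a basis $e_i$ of $L$ together with integers $a_i$. It defines $P$ and $V$ as above. Let $W_b\subseteq V$ be the reduction of $\mathcal W_b\cap V[[t]]$ modulo $t$. We call the bundle $E=(P,W)$ a *reduction* of $M$. Twists of reductions are reductions. Among the reductions with all slopes nonnegative, choose one of least degree.

We claim that its slopes are less than $1$. Write $E=E_1\oplus E_2$, where $E_1$ collects the summands of slope at least $1$, and suppose $E_1\ne0$. After a homogeneous change of basis, the frame is adapted to this decomposition, and $V=V_1\oplus V_2$. Increase by one the degrees of the basis vectors of $E_1$. This replaces $V$ by $V'=t^{-1}V_1\oplus V_2$.

Choose a basis of $\mathcal W_b\cap V[[t]]$ consisting of lifts $f_i$ of a basis of $W_b\cap V_1$ and lifts $g_j$ of a basis of $W_b\cap V_2$. The vectors $t^{-1}f_i$ and $g_j$ lie in $V'[[t]]$. Modulo $tV'[[t]]$, the $g_j$ give a basis of $W_b\cap V_2$, and the $t^{-1}f_i$ project to a basis of $t^{-1}(W_b\cap V_1)$. So the new reduction $E'$ is an extension
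$$0\to E_2\to E'\to E_1(-1)\to0 .$$
By (T1) its slopes are nonnegative. Its degree is smaller than that of $E$, a contradiction. This proves the claim.

Next we show $M\cong\hat E$. We have $\mathcal W=g(W\otimes\mathbb K)$ for some $g\in1+t\operatorname{End}(V)[[t]]$. Suppose $g\equiv1+t^jg_j\pmod{t^{j+1}}$ with $j\ge1$. By Lemma 4(ii), write $g_j=\alpha+\pi$ with $\alpha\in\mathfrak A_j$ and $\pi\in\mathfrak p$. Replace $g$ by
$$(1+t^j\alpha)^{-1}\,g\,(1+t^j\pi)^{-1}\equiv 1 \pmod{t^{j+1}}.$$
This changes $\mathcal W$ by an automorphism of $L$. The process converges $t$-adically, so $M\cong\hat E$.

For uniqueness, let $E$ and $E'$ have slopes in $[0,1)$. An isomorphism $\hat E\to\hat E'$ is a series $\sum t^jg_j$, where $g_j$ is induced by a map $E\to E'(j)$. By (T1), neither this series nor its inverse has terms with $j<0$. Their constant terms therefore lift to maps $E\to E'$ and $E'\to E$ that are mutually inverse on the fibres. By Lemma 4(i), these maps are mutually inverse. ∎

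### 3.3. The formula

From now on, fix $m=(m_1,\dots,m_6)$ with sum $n$ and with entries differing by at most one. A bundle *has block sizes $m$* if $\dim\bar E_b=m_b$ for all $b$. Call two bundles *equivalent* if one is obtained from the other by twisting its summands independently. For narrow $E$, write $w(E)=w(\operatorname{End}E)$.

**Theorem 6.** *Let $\mathcal R$ be any set of narrow representatives for the equivalence classes of bundles with block sizes $m$. Then*
$$k(U_n(q))=\sum_{E\in\mathcal R}w(E).$$

*Proof.* Map $GL_n(\mathbb K)/\tilde U$ to the set of six-step flags in $\mathbb K^n$ with block sizes $m$. The fibre is $G(\mathbb K)/\tilde U$. The $GL_n(\mathcal O)$-orbits on six-step flags are the isomorphism classes of flagged lattices. By Lemma 5, these are represented exactly once by the $\hat E$ with $E\in\mathcal R$. By Lemma 4(iii), the stabilizer of $\hat E$ acts on the fibre through $H_{\operatorname{End}E}$. Now apply (9) and Lemma 3. ∎

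We choose $\mathcal R$ as follows. The *variance* of $E$ is
$$\sigma^2(E)=\frac1n\sum_Xr_X(\mu_X-\mu_E)^2=\frac1{2n^2}\sum_{X,Y}r_Xr_Y(\mu_X-\mu_Y)^2,$$
where $X$ and $Y$ run over the summands. In each class, choose a bundle of least variance and twist it so that $0\le\deg E<n$. Every $E\in\mathcal R$ then satisfies
$$|\mu_X-\mu_E|<\tfrac12\ \text{ for all summands }X,\qquad \sigma^2(E)\le\tfrac1{12}.\tag{11}$$

To see the first inequality, suppose $|\mu_X-\mu_E|\ge\frac12$. Twisting $X$ one step towards $\mu_E$ does not increase the mean square distance from $\mu_E$. It also moves the mean, so it strictly lowers the variance.

For the second, take the representative with slopes in $[\xi-\frac12,\xi+\frac12)$. Its mean square distance from $\xi$, averaged over $\xi\in[0,1]$, is $\frac1{12}$.

In particular, the bundles in $\mathcal R$ are narrow and have slopes in $(-1,2)$.

## 4. The order of magnitude

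Put $N=\sum_b\binom{m_b}2$. Put $\epsilon_n=0$ if $6\mid n$, and $\epsilon_n=1$ otherwise. Writing $n=6h+\rho$ with $0\le\rho<6$, one checks that
$$\nu(n)=3h^2+3h+\rho h+\rho-\epsilon_n=n+N-\epsilon_n.\tag{12}$$

**The lower bound in Theorem 1(a).** Cut $n\times n$ matrices into blocks of sizes
$$(n_1,\dots,n_6)=(0,h,2h,2h,h,0)+(1^\rho,0^{6-\rho}).$$
Project the strictly block upper triangular matrices to the blocks just above the diagonal. This map is equivariant for conjugation by $U_n(q)$, which acts on the target through $\prod U_{n_i}(q)$. Hence
$$\log_q k(U_n(q))\ge\sum n_in_{i+1}-\sum\binom{n_i}2=\nu(n).$$

**A first upper bound.** For $E\in\mathcal R$, let $A=\operatorname{End}E$ and $J=\operatorname{rad}A$. Write $A/J=\prod_iM_{d_i}(\mathbb F_{Q_i})$, where the $d_i$ are the multiplicities of the distinct summands. Define $s(E)$ by $q^{s(E)}=\prod Q_i^{d_i}$. A special summand contributes $1$ to $s(E)$. A homogeneous summand contributes the degree of its point.

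Since $J$ is nilpotent, it lies in $\mathfrak n_0=\mathfrak n_{F_0}$ for some complete flag $F_0$. A Bruhat cell of dimension $\ell$ contains $q^\ell$ flags $F$, each with $|\mathfrak n_0\cap\mathfrak n_F|=q^{N-\ell}$. Hence
$$\sum_F|\mathfrak n_0\cap\mathfrak n_F|=q^N\prod_b m_b!\le n!\,q^N.\tag{13}$$

**Lemma 7.** *For $E\in\mathcal R$,*
$$w(E)\le4^n\,n!\;q^{n+N-s(E)}\prod_i\frac{k(U_{d_i}(Q_i))}{|U_{d_i}(Q_i)|}.$$

*Proof.* The image of $1+(A\cap\mathfrak n_F)$ in $(A/J)^\times$ has order a power of $q$. By Sylow's theorem it is conjugate into $\prod U_{d_i}(Q_i)$. Hence
$$\operatorname{com}(A\cap\mathfrak n_F)\le|J\cap\mathfrak n_F|^2\prod_i|U_{d_i}(Q_i)|\,k(U_{d_i}(Q_i)).$$
Use $|J\cap\mathfrak n_F|^2\le|J|\,|\mathfrak n_0\cap\mathfrak n_F|$, and sum over $F$ by (13). Finally, $|A^\times|=|J|\prod|GL_{d_i}(Q_i)|$ and $|GL_d(Q)|\ge\frac14Q^d|U_d(Q)|^2$. ∎

The *shape* of $E$ is the list recording, for each summand, its slope, its length in its tube, and one further datum. For a special summand this datum is its socle in the tube, for which there are $11$ choices. For a homogeneous summand it is the degree of its point.

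At most $(2n)^{Cn}$ shapes occur in $\mathcal R$. Given the shape, $E$ is determined by the points of its homogeneous summands, and there are at most $q^e$ choices for a point of degree $e$. So for a shape with $j$ special summands,
$$\sum_{E\text{ of this shape}}q^{-s(E)}\le q^{-j}.\tag{14}$$

By (T3), homogeneous bundles have rank divisible by $6$, so $j\ge\epsilon_n$. Theorem 6, Lemma 7, (12) and (14) now give
$$k(U_n(q))\le(2n)^{Cn}\,q^{\nu(n)}.\tag{15}$$
This already proves that Higman's constant $1/12$ is sharp.

## 5. The asymptotic formula

In this section $n$ is larger than a suitable absolute constant. Write $w(E)=w_0(E)+w_1(E)$, where $w_0$ is the contribution of the commuting pair $(0,0)$:
$$w_0(E)=\frac{D}{|\operatorname{Aut}E|},\qquad D=\prod_b\prod_{i=1}^{m_b}(q^i-1)\le q^{n+N}\le q^{\nu(n)+1}.$$

### 5.1. The main term

Let $\mathcal S\supseteq\mathcal R$ be the set of all bundles with block sizes $m$ and degree in $[0,n)$.

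For each type, exactly $n$ values of $\deg E_0$ give a degree in $[0,6n)$. So the bundles with block sizes $m$ and degree in $[0,6n)$ have mass $nS(n)G_2(n)G_3(n)\binom nm_q$. They form six disjoint twists of $\mathcal S$. By (5), for every $n\ge1$,
$$D\cdot\operatorname{mass}(\mathcal S)=\frac n6Z(n).\tag{16}$$

**Lemma 8.** *We have $\operatorname{mass}(\mathcal S\setminus\mathcal R)\le q^{-cn}$.*

*Proof.* Suppose all slopes of $E\in\mathcal S$ are at distance less than $\frac14$ from $\mu_E$. Any two of them then differ by less than $\frac12$, so twisting the summands by unequal amounts strictly increases the variance. Hence $E\in\mathcal R$.

Thus each $E\in\mathcal S\setminus\mathcal R$ has an extreme slope at distance at least $\frac14$ from $\mu_E$. Separate the summands of that slope from the rest. This gives $E=E'\oplus E''$, with all slopes of $E'$ below all slopes of $E''$. The ranks and degrees satisfy
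$$\Delta:=r'd''-r''d'=nr''(\mu_{E''}-\mu_E)=nr'(\mu_E-\mu_{E'})\ge n/4 .$$

Put $T=|v(E')|^2+|v(E'')|^2$. By (4), $\hom(E',E'')\ge\max(0,\Delta/6-CT)$. For a small absolute constant $\eta>0$, it follows that
$$\hom(E',E'')\ge\eta\Delta-T/4.$$
Also $|\operatorname{Aut}E|=|\operatorname{Aut}E'|\,|\operatorname{Aut}E''|\,q^{\hom(E',E'')}$.

Apply (6) to $E'$ and $E''$, and sum over $v(E')$ and $v(E'')$. The bundles with given $r',d',d''$ have mass at most $Cq^{-\eta\Delta}$. These three numbers are determined by $r'$, $\deg E$ and the integer $\Delta$. So the total mass is at most $Cn^2\sum_{\Delta\ge n/4}q^{-\eta\Delta}$. ∎

It remains to prove that $\sum_{E\in\mathcal R}w_1(E)\le q^{\nu(n)-cn}$.

### 5.2. Bundles with a highly repeated summand

Fix a small absolute constant $\varepsilon>0$, to be chosen in §5.4. Constants named $C$ do not depend on $\varepsilon$. Call $E\in\mathcal R$ *sparse* if it has at most $\varepsilon n$ special summands and at most $\varepsilon n$ summands in any one tube.

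**Lemma 9.** *The sum of $w(E)$ over the non-sparse $E\in\mathcal R$ is at most $q^{\nu(n)-cn^2}$.*

*Proof.* At most $\varepsilon n/2$ summands have rank greater than $2/\varepsilon$. So a non-sparse bundle has at least $\varepsilon n/2$ summands of rank at most $2/\varepsilon$ that are either all special or all in one tube.

The slopes of these summands lie in $(-1,2)$ and have denominators at most $2/\varepsilon$. Their lengths are at most $2/\varepsilon$. They therefore fall into a number of isomorphism classes bounded in terms of $\varepsilon$ alone. Hence some multiplicity $d_i$ is at least $\varepsilon'n$, where $\varepsilon'>0$ depends only on $\varepsilon$.

By (15), the corresponding factor in Lemma 7 is at most $(2n)^{Cn}q^{-d_i^2/3}$. The other factors are at most $1$. Now sum using (14). ∎

### 5.3. Two estimates for endomorphisms

The rank of an endomorphism means the rank of its image as a sheaf. The first estimate shows that having a nilpotent endomorphism of rank $r$ is rare.

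**Lemma 10.** *For $1\le r<n$, put $L(r)=\frac1{12}\max\big(2r(n-r),\,rn\big)$. Then*
$$\sum_{E\in\mathcal R}\frac{(q-1)^n}{|\operatorname{Aut}E|}\,\#\{(F,\theta):\theta\in \operatorname{End}E\cap\mathfrak n_F,\ \operatorname{rank}\theta=r\}\le(Cn)^{3r}q^{\nu(n)+1-L(r)}.$$

*Proof.* A pair $(E,F)$ is a parabolic bundle on $\mathbb P^1$ with a two-step flag, a three-step flag and a complete flag. By Lemma 4(i), $\theta$ is a nilpotent endomorphism of it. Its partition $\lambda$ has $\lambda_1=n-r$.

The slopes of $E$ are bounded. By (T1), the degrees of the line subbundles of $E_0$ are therefore bounded above by an absolute constant. After tensoring with a fixed line bundle on $\mathbb P^1$, all our triples $(E,F,\theta)$ occur in (7), with $0\le-\deg \mathcal E_0\le Cn$.

Evaluate (7) at $z=1-\frac1{2n}$. Each of our triples is then counted with a weight $z^{-\deg\mathcal E_0}\ge c$. In the denominator of (7), use
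$$1-z^{l+1}\ge\tfrac1{2n},\qquad q^a-z^{l+1}\ge q^a-1\ \ (a\ge1),\qquad q^{a+1}-z^l\ge q^{a+1}-1.$$
In the numerator, increase $z$ to $1$ and use (8). Sum over the types of the first two flags and multiply by $(q-1)^n$. The contribution of $\lambda$ is at most
$$C\,\frac{n!}{\prod\lambda_i!}\prod_i2n\,Z(\lambda_i).$$

There are at most $2^r$ partitions with $\lambda_1=n-r$. Each has at most $r+1$ parts, and $n!/\prod\lambda_i!\le n^r$. By (3), $Z(\lambda_i)\le Cq^{\lambda_i(\lambda_i+6)/12}$. Finally,
$$\sum\lambda_i^2\le\min\big((n-r)^2+r^2,\ n(n-r)\big)=n^2-12L(r).$$
Combining these bounds proves the lemma. ∎

The second estimate limits the number of choices for the other member of a commuting pair.

**Lemma 11.** *Let $E\in\mathcal R$ be sparse.*

(i) *At most $Cn^2q^{rn(1/12+C\varepsilon)}$ endomorphisms of $E$ have rank at most $r$.*

(ii) *We have $\dim\operatorname{End}E\le(0.41/12+C\varepsilon)\,n^2$.*

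*Proof.* Let $X$ be any indecomposable bundle. By (4), (T1)–(T3) and sparseness,
$$\hom(E,X)+\hom(X,E)\le\frac{r_X}6\sum_Yr_Y|\mu_Y-\mu_X|+C\varepsilon n\,r_X,\tag{17}$$
where $Y$ runs over the summands of $E$. Indeed, the term $B$ in (4) is bounded, and it vanishes unless $Y$ is special. The summands of slope $\mu_X$ contribute at most $2\varepsilon n\,r_X$.

(i) The function $\xi\mapsto\sum_Yr_Y|\mu_Y-\xi|$ is convex. By (11) it equals $n/2$ at $\xi=\mu_E\pm\frac12$, so it is at most $n/2$ between these points.

Let $I$ be the image of an endomorphism of rank at most $r$. It is both a subsheaf and a quotient of $E$, so its slopes lie between $\mu_E-\frac12$ and $\mu_E+\frac12$. Applying (17) to its summands gives
$$\hom(E,I)+\hom(I,E)\le rn(1/12+C\varepsilon).$$
The number of endomorphisms with image isomorphic to $I$ is at most
$$|\operatorname{Hom}(E,I)|\,|\operatorname{Hom}(I,E)|\,/\,|\operatorname{Aut}I|.$$
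There are at most $Cn^2$ possibilities for the rank and degree of $I$. By (6), each possibility accounts for mass at most $C$. This proves (i).

(ii) Sum (17) over the summands $X$ of $E$ and apply the Cauchy–Schwarz inequality. This gives
$$\dim\operatorname{End}E\le\frac{n^2}{12}\sqrt{2\sigma^2(E)}+C\varepsilon n^2 .$$
By (11), the square root is at most $\sqrt{1/6}<0.41$. ∎

### 5.4. Proof of Theorem 1(a) and (b)

Let $E$ be sparse and let $1\le r<n$. We compare Lemma 11 with $L(r)$.

* If $r\le0.45n$, then $L(r)\ge1.1\,rn/12$, and we use part (i).
* If $r>0.45n$, then $L(r)\ge rn/12$ and $0.41n^2\le0.92\,rn$, and we use part (ii).

In both cases the number of endomorphisms of rank at most $r$ is at most $Cn^2q^{L(r)-rn/150+C\varepsilon rn}$. Choose $\varepsilon$ so that $C\varepsilon\le1/300$ in this bound.

The quantity $w_1(E)$ counts triples $(F,\theta,\theta')$ with $(\theta,\theta')\ne(0,0)$. At the cost of a factor $2$, we may assume $\operatorname{rank}\theta'\le\operatorname{rank}\theta=r$. Count the pairs $(F,\theta)$ by Lemma 10, and count $\theta'$ by the bound just obtained. This gives
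$$\sum_{E\text{ sparse}}w_1(E)\le q^{\nu(n)+1}\sum_{r\ge1}\big((Cn)^5q^{-n/300}\big)^r\le q^{\nu(n)-cn}.$$

Together with Theorem 6, (16), and Lemmas 8 and 9, this proves (b). The upper bound in (a) follows from (b) and (3) when $n\ge n_0$, and from (15) when $n<n_0$. ∎

## 6. The leading coefficient for every $n$

We now prove Theorem 1(c). The case $n=7$ is known [PS], so fix $n\ne7$. Implied constants may depend on $n$. By Lim's bound (1), it suffices to prove the upper bound.

Call a subset of $\mathcal R$ *negligible* if it contributes $O(q^{\nu(n)-1})$ to $\sum w(E)$. By Lemma 7 and (14), the bundles with more than $\epsilon_n$ special summands are negligible. We also gain a factor $q$ in (14) whenever the tube of some homogeneous summand is restricted to $O(1)$ possibilities by the other summands.

We may therefore assume that $E$ has at most one special summand and that its summands lie in distinct tubes. Then $A/J$ is a product of fields, so $A\cap\mathfrak n_F=J\cap\mathfrak n_F$.

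If $J=0$, then $w(E)=w_0(E)$. By (16) and (3), these bundles contribute at most $K_nq^{\nu(n)}+O(q^{\nu(n)-1})$. We show that the bundles with $J\ne0$ are negligible.

**Step 1. We may assume that there are subspaces $I_b\subseteq\bar E_b$ with**
$$J=\bigoplus_b\operatorname{Hom}(\bar E_b/I_b,\,I_b).\tag{18}$$

In a noncommutative algebra, at most a fraction $2/q$ of all pairs commute. So the estimate $\operatorname{com}(J\cap\mathfrak n_F)\le|J|\,|\mathfrak n_0\cap\mathfrak n_F|$ used in Lemma 7 improves by a factor $2/q$, unless $J$ is commutative and $J=\mathfrak n_0\cap\mathfrak n_F$. We may assume that this exception occurs for some $F$.

Choose a basis adapted to both $F_0$ and this $F$. In each block, $J$ is then spanned by the matrix units $e_{ij}$ with $i<j$ and $\pi(i)<\pi(j)$, for some permutation $\pi$.

Suppose $[e,J]\not\subseteq J$ for some matrix unit $e\in\mathfrak n_0$. The $q$ conjugates of $J$ by the elements of $1+\mathbb Fe$ are then distinct, and each equals $\mathfrak n_0\cap\mathfrak n_F$ for the same number of flags. So the flags with $\mathfrak n_0\cap\mathfrak n_F=J$ account for at most a fraction $1/q$ of the sum (13). Such bundles are negligible.

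Otherwise $J$ is a Lie ideal of $\mathfrak n_0$. If $\pi(l)<\pi(l+1)$, then $J$ contains every $e_{ij}$ with $i\le l<j$. Since $J$ is commutative, $\pi$ has at most one such ascent. This gives (18).

Take $I_b=0$ in the blocks where $J$ vanishes. Then $\bigoplus I_b=J\bar E$ is stable under $A$, so it splits along the summands of $E$. Put $I_{X,b}=I_b\cap\bar X_b$. For summands $X$ and $Y$,
$$J\cap\operatorname{Hom}(X,Y)=\bigoplus_b\operatorname{Hom}(\bar X_b/I_{X,b},\,I_{Y,b}).\tag{19}$$
Note also that $J^2=0$.

**Step 2. If a summand $X$ has $\operatorname{rad}\operatorname{End}X\ne0$, then $X$ is special of rank $7$, and this radical has dimension one.**

By (19), the radical contains a map $\theta$ that has rank one on $\bar X$. The kernel and cokernel of $\theta$ are bundles, because they lie in the tube of $X$. Hence the image of $\theta$ is a line bundle.

A line bundle is simple in its tube and has $\tau$-orbit of size six. So the tube of $X$ has six simple objects, all line bundles. In this tube $\operatorname{End}X=\mathbb F[z]/(z^l)$, where $z$ has rank $r_X-6$. Since $J^2=0$, we have $l=2$. Thus $\theta$ is a multiple of $z$, and $r_X=7$.

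It follows from (19) that, for a homogeneous summand $Y$, each $I_{Y,b}$ is $0$ or $\bar Y_b$. For any summand $X$, each $I_{X,b}$ is $0$, $\bar X_b$, or $(\operatorname{rad}\operatorname{End}X)\bar X_b$.

**Step 3. The remaining bundles with two different slopes are negligible.**

Such a bundle has summands $X$ and $Y$ with $Y$ homogeneous and $\delta=|\mu_X-\mu_Y|\in(0,1)$. By (19) and Step 2, there is a subspace $T=\bigoplus T_b\subseteq\bar X$ such that
$$\operatorname{Hom}(Y,X)=\bigoplus_b\operatorname{Hom}(\bar Y_b,T_b)\quad\text{if }\mu_Y<\mu_X,$$
$$\operatorname{Hom}(X,Y)=\bigoplus_b\operatorname{Hom}(\bar X_b/T_b,\bar Y_b)\quad\text{if }\mu_X<\mu_Y.$$
Given $X$, there are at most $3^6$ possibilities for $T$.

By (4), (T1) and (T3), the displayed space has dimension $\delta r_Xr_Y/6$. Every $\bar Y_b$ has dimension $r_Y/6$, so $0\ne T\ne\bar X$.

Let $X'\subset X$ be the preimage of $T$, so that $X^-\subsetneq X'\subsetneq X$. The slopes of $X'$ lie in $[\mu_X-1,\mu_X]$, and their mean lies strictly inside this interval. In the first case $\operatorname{Hom}(Y,X)=\operatorname{Hom}(Y,X')$. In the second case, restriction embeds $\operatorname{Hom}(X,Y)$ in $\operatorname{Hom}(X',Y^-)$.

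Suppose that no summand $X''$ of $X'$ lies in the tube of $Y$ or of $Y^-$. In the two cases respectively, (4) and (T1)–(T3) give
$$\hom(Y,X')=\frac{r_Y}6\sum_{X''}r_{X''}\max(0,\,\mu_{X''}-\mu_Y),$$
$$\hom(X',Y^-)=\frac{r_Y}6\sum_{X''}r_{X''}\max(0,\,\mu_Y-1-\mu_{X''}).$$
In the relevant sum, every maximum is at most $\delta$ and at least one is smaller. The dimension is therefore less than $\delta r_Xr_Y/6$, a contradiction.

So $X$ restricts the tube of $Y$ to $O(1)$ possibilities, and these bundles are negligible.

**Step 4. No bundle with $J\neq0$ remains.**

All summands now have the same slope and lie in distinct tubes. By (T2), $J=\bigoplus_X\operatorname{rad}\operatorname{End}X$. If $J\ne0$, Step 2 shows that $J$ has dimension one and comes from a special summand $X$ of rank $7$.

By (18), the block $\bar E_b$ on which $J$ acts has dimension two, so it equals $\bar X_b$. Any other summand would be homogeneous and would meet every block. Hence $E=X$ and $n=7$, which we excluded.

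This completes the proof of Theorem 1. ∎
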